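\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}

\title{On the Busemann functions of planar polymer and percolation\\ models near their continuum limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two planar lattice models with general i.i.d.\ weights: the directed polymer at small inverse temperature, and last-passage percolation in directions close to an axis. Over bounded rescaled times they are approximated by the KPZ equation and by Brownian last-passage percolation. We prove that, for the spatial increments of the free energy, these approximations hold uniformly in time and therefore commute with the infinite-volume limit. In particular, the Busemann functions converge, jointly in finitely many directions, to the KPZ horizon and to the stationary horizon. No upper bound is imposed on the length of the paths, and no regularity of the lattice limit shape is assumed. As an application, we show that the fixed points of the $\cdot/GI/1$ queue have a Brownian heavy-traffic limit whose variance is that of the service time.

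\vspace{3mm}
\noindent\textit{Keywords and phrases}: Busemann function; Directed polymer; Heavy traffic; KPZ horizon; Last-passage percolation; Stationary horizon.
\end{abstract}

\section{Introduction}

Let $(\omega_{k,x})$ be i.i.d.\ copies of a variable $\omega_0$ with mean $0$ and variance $1$, and let $\ve>0$ be a small parameter. We study two models built on these weights. Each has a time unit $\tau$, a mesh $\delta$ and a set $\X_k$ of sites at time $k$. The weights are indexed by $k\geq1$ and $x\in\X_k$.

\medskip\noindent
(P) \emph{Directed polymer.} Assume that $\lambda(\beta)=\log E e^{\beta\omega_0}$ is finite for small $|\beta|$. Put $\tau=4\ve^4$, $\delta=4\ve^2$ and $\X_k=\delta(\Z+k/2)$. With $S$ the symmetric random walk with steps $\pm\delta/2$, define
\[
L_{k,n}(x,y)=\log\mathbf E\Big[\exp\Big(\sum_{i=k+1}^n(\ve\omega_{i,S_i}-\lambda(\ve))\Big)1_{\{S_n=y\}}\,\Big|\,S_k=x\Big].
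\]
(L) \emph{Last-passage percolation.} Assume that $\int_0^\infty P(|\omega_0|>u)^{1/2}\,du<\infty$, which holds if some moment of order greater than $2$ is finite. Put $\tau=1$, $\delta=\ve^2$, $\X_k=\delta\Z$ and
\[
L_{k,n}(x,y)=\ve\max_{x=x_k\leq x_{k+1}\leq\dots\leq x_n=y}\ \sum_{i=k+1}^n\ \sum_{x_{i-1}\leq z\leq x_i}\omega_{i,z}.
\]
In both cases $L_{k,n}(x,y)=-\infty$ if no path joins the two sites, and we write $L_n=L_{0,n}$. Our object is the process
\begin{equation}\label{incr}
x\mapsto L_n(x,y)-L_n(0,y).
\end{equation}
Its limit as $n\to\infty$, with $\ve$ fixed and $y/n$ convergent, is called a Busemann function. We determine the limit law of \eqref{incr} when $\ve\to0$ and $n\tau\to\infty$ at any relative speed.

Busemann functions are the stationary states of these models, and they govern the infinite polymers and geodesics. Their laws are explicit in exactly solvable cases, such as exponential last-passage percolation \cite{FS} and the inverse-gamma polymer \cite{BFS}. For general weights, generalized Busemann functions have been constructed in \cite{MP,GRS,JR}, and their continuity in the weights on a fixed lattice is studied in \cite{JRS26}. These constructions do not identify their distribution.

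When $n\tau$ stays bounded, both models have universal limits. Model (P) converges to the KPZ equation \cite{AKQ}, and model (L) to Brownian last-passage percolation \cite{GW}. The Busemann processes of these limits are known. The first is the KPZ horizon \cite{JRS,GRSS}. The second is, up to reflection and scaling, a part of the stationary horizon \cite{SS2}, which Busani \cite{Bus} obtained from exponential weights and conjectured to be universal. This raises the question whether the lattice Busemann functions converge to the continuum ones, that is, whether the limits $\ve\to0$ and $n\to\infty$ can be exchanged. Sepp\"al\"ainen and Sorensen \cite{SS2} proved this in model (L) for exponential weights and two directions, and they expect it for the full process. The KPZ horizon was derived in \cite{GRSS} from the solvable O'Connell--Yor polymer. For general weights, the Brownian couplings of \cite{BS,BM} apply when the height of the rectangle is at most a small power of its width, and so do not reach the infinite-volume limit. To our knowledge, the exchange of limits had been justified only for the time constants, by Martin \cite{Mar} for (L) and by Nakashima \cite{Nak} for (P).

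We prove that the limits can be exchanged for all the weight distributions above, jointly in any finite number of directions. Two special cases can be stated in lattice units, with $B$ a standard two-sided Brownian motion. Let $Z_n(i)$ be the partition function at inverse temperature $\ve$ of simple random walk paths from $(0,i)$ to $(n,0)$, with $i$ and $n$ even. Then
\[
\log Z_n\big(x/(2\ve^2)\big)-\log Z_n(0)\xrightarrow{d}B(x)\qquad\text{whenever }\ve\to0,\ n\ve^4\to\infty.
\]
Let $G(N,n)$ be the last-passage time across a rectangle of width $N$ and height $n$. Then
\[
\sqrt{n/N}\,\big\{G(N+xN/n,n)-G(N,n)\big\}\xrightarrow{d}B(x)+x\qquad\text{whenever }n\to\infty,\ n/N\to0.
\]

The difficulty is that the lattice limit shape is only known to be close to a curved one. Straightness estimates summed over all scales are therefore unavailable, and a priori bounds on nearest-neighbor increments blow up under the rescaling. We use two inequalities instead. The first (Proposition \ref{energy}) says that a profile which is rough at an intermediate scale produces excess free energy, so convergence of the time constant rules out such roughness. The second (Lemma \ref{three}) turns information on the slope of a profile into a bound on its local increments. Several ingredients have precedents. Averaging over the length of the paths is used in \cite{DH,JR}. The growth rate of the height is used to bound its gradient in \cite{DGR}, for the smoothly forced Burgers equation. Local increments are compared by path crossing in \cite{CP}.

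Section \ref{sec:main} states and proves the main theorem, given a proposition on the free energy. Section \ref{sec:queue} applies it to queues in series. The proposition is proved in Section \ref{sec:app}.

\subsection*{General notation}

Unless stated otherwise, limits are taken along an arbitrary sequence $\ve\to0$, and the dependence of $n$, $y$, etc.\ on $\ve$ is suppressed. We write $o_P$ for small order in probability and $\bar f=f-f(0)$. A lattice function is extended by linear interpolation, and any function is extended by constants outside the interval where it is finite. The space $C(\R)$ carries the topology of locally uniform convergence. We put $\bigoplus_y u_y=\log\sum_ye^{u_y}$ in model (P) and $\bigoplus_yu_y=\sup_yu_y$ in model (L).

\section{Main result}\label{sec:main}

We first describe the continuum models. In case (P), let $\cZ(s,x;t,y)$ be the Green's function of $\partial_t\cZ=\frac12\partial_y^2\cZ+\cZ\xi$, with $\xi$ space-time white noise. Set
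\[
\cL_t(x,y)=\log\cZ(0,x;t,y),\qquad \Pi=\R,\qquad\Lambda(p)=\frac{p^2}2-\frac1{24}.
\]
In case (L), let $B_1,B_2,\dots$ be independent two-sided Brownian motions. For integer $t\geq1$ set
\[
\cL_t(x,y)=\max_{x=x_0\leq\dots\leq x_t=y}\sum_{i=1}^t\{B_i(x_i)-B_i(x_{i-1})\},\qquad\Pi=(-\infty,0),\qquad\Lambda(p)=-\frac1p.
\]
In both cases $\Lambda$ is smooth and strictly convex on $\Pi$. We use two known results.

\medskip\noindent
(F1) If $m\tau\to t\in(0,\infty)$, then $L_m-\log\delta$ in case (P), and $L_m$ in case (L), converges in law to $\cL_t$, locally uniformly in $(x,y)$. In case (L) the domain is $\{x\leq y\}$. See \cite{AKQ} for (P). For (L) this follows from Donsker's theorem \cite{GW}.

\medskip\noindent
(F2) For each $p\in\Pi$, almost surely, $\cL_t(\cdot,\Lambda'(p)t)-\cL_t(0,\Lambda'(p)t)$ converges locally uniformly as $t\to\infty$. The limit $\cB^p$ is a two-sided Brownian motion with variance $1$ and drift $p$. For (P) this is proved in \cite{JRS} (see Theorem 3.16 there), with time reversed. For (L) see \cite{ARS,SS1}. There, pointwise convergence implies locally uniform convergence because $x\mapsto\cL_t(x,y)+B_1(x)$ is monotone on $(-\infty,y]$.

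\medskip
The joint laws of the $\cB^p$ are given explicitly in \cite{GRSS} for (P) and in \cite{SS2} for (L). Our result covers both a fixed endpoint and general boundary data.

\begin{theorem}\label{main}
Consider either model and let $p_1,\dots,p_d\in\Pi$. For each $i$, let $T_i=n_i\tau\to\infty$, and let $H_i$ have one of the following forms.
\begin{itemize}
\item[(i)] $H_i=L_{n_i}(\cdot,y_i)$, where $y_i\in\X_{n_i}$ is nonrandom and $y_i/T_i\to\Lambda'(p_i)$.
\item[(ii)] $H_i=\bigoplus_y\{L_{n_i}(\cdot,y)+f_i(y)\}$, where $f_i:\X_{n_i}\to\R$ is random, may depend on $\omega$, and satisfies
\begin{equation}\label{data}
\sup_y\frac{|f_i(y)-p_iy|}{T_i+|y|}\xrightarrow{p}0.
\end{equation}
\end{itemize}
Then $(\bar H_1,\dots,\bar H_d)\xrightarrow{d}(\cB^{p_1},\dots,\cB^{p_d})$ in $C(\R)^d$.
\end{theorem}

In case (ii), $H_i$ is finite with probability tending to one, as the proof shows. The $p_i$ need not be distinct. Thus two such profiles with the same $p$ have asymptotically the same increments, however different their lengths are.

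Since $n$ may grow arbitrarily fast, the theorem contains the iterated limit.

\begin{cor}
For each small $\ve$, let $\nu_\ve$ be a weak limit point, as $n\to\infty$, of the joint law of $L_n(\cdot,y_{n,i})-L_n(0,y_{n,i})$, $1\leq i\leq d$, where $y_{n,i}/(n\tau)\to\Lambda'(p_i)$. For instance, $\nu_\ve$ may be the joint law of the Busemann functions, when they exist. Then $\nu_\ve$ converges to the law of $(\cB^{p_1},\dots,\cB^{p_d})$ as $\ve\to0$.
\end{cor}

\begin{proof}
Choose $n\geq1/(\ve\tau)$ such that the law at length $n$ is within Prokhorov distance $\ve$ of $\nu_\ve$, and $|y_{n,i}/(n\tau)-\Lambda'(p_i)|\leq\ve$ for all $i$. Apply Theorem \ref{main}.
\end{proof}

It also shows that (F1) is uniform in time at the level of increments.

\begin{cor}
Let $v=\Lambda'(p)$, and let $y_n\in\X_n$ be a site nearest to $vn\tau$. As $\ve\to0$, the Prokhorov distance between the laws of $L_n(\cdot,y_n)-L_n(0,y_n)$ and $\cL_{n\tau}(\cdot,vn\tau)-\cL_{n\tau}(0,vn\tau)$ tends to $0$ uniformly over $n\geq1/\tau$.
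\end{cor}

\begin{proof}
Along subsequences where $n\tau$ has a finite limit, use (F1). Along those where $n\tau\to\infty$, use Theorem \ref{main} and (F2).
\end{proof}

The rest of this section proves Theorem \ref{main}. In both models, kernels on disjoint time intervals are independent, their joint law is invariant under lattice shifts, and
\begin{align}
L_{k,n}(x,z)&=\textstyle\bigoplus_y\{L_{k,m}(x,y)+L_{m,n}(y,z)\}&&(k<m<n),\label{comp}\\
L_n(x,y')+L_n(x',y)&\leq L_n(x,y)+L_n(x',y')&&(x\leq x',\ y\leq y').\label{quad}
\end{align}
Inequality \eqref{quad} holds because a path from $x$ to $y'$ meets any path from $x'$ to $y$, and one can exchange their tails at the first common site. Define the tilted free energy
\[
H_n^p(x)=\textstyle\bigoplus_y\{L_n(x,y)+py\},\qquad p\in\Pi.
\]
The process $H_n^p(x)-px$, $x\in\X_0$, is stationary. The next proposition is our only input on the lattice models at large times.

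\begin{prop}\label{free}
Let $p\in\Pi$. For small $\ve$, the variable $H_n^p(0)$ is integrable for every $n$. If $T=n\tau\to\infty$, then $H_n^p(0)/T\to\Lambda(p)$ in $L^1$.
\end{prop}

Its proof, given in Section \ref{sec:app}, is independent of what follows. By stationarity, it gives
\begin{equation}\label{lln}
H_n^p(x)=px+T\Lambda(p)+o_P(T)\qquad\text{for all nonrandom }x=x(\ve)\in\X_0.
\end{equation}

Let $Y_n^p$ be the endpoint of the tilted path from $0$. In (P), its conditional law given $\omega$ is proportional to $e^{L_n(0,y)+py}$. In (L), it is the leftmost maximizer of $L_n(0,y)+py$. For $q\in\Pi$ and $y\in\R$, both models satisfy
\begin{gather*}
P\big((q-p)(Y_n^p-y)\geq0\,\big|\,\omega\big)\leq\exp\{H_n^q(0)-H_n^p(0)-(q-p)y\},\\
(q-p)E[Y_n^p\mid\omega]\leq H_n^q(0)-H_n^p(0).
\end{gather*}
Taking $q$ close to $p$ on either side and using Proposition \ref{free}, we obtain
\begin{equation}\label{endpoint}
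Y_n^p/T\xrightarrow{p}\Lambda'(p),\qquad EY_n^p/T\to\Lambda'(p).
\end{equation}

We need three definitions.
\begin{itemize}
\item A random function $H:\X_0\to\R$ is a \emph{solution of depth $n$} if $H=\bigoplus_y\{L_n(\cdot,y)+f(y)\}$ for some random $f$. By \eqref{comp}, $H_{n'}^p$ is a solution of every depth $n\leq n'$.
\item $H$ has \emph{slope $p$ at scale $T$} if, for every $u\in\R$, there are nonrandom $z\in\X_0$ with $z/T\to u$ and $\bar H(z)=pz+o_P(T)$.
\item We write $K\preceq H$ if, for every $M>0$,
\[
\sup_{-M\leq a\leq b\leq M}\big[\{K(b)-K(a)\}-\{H(b)-H(a)\}\big]\xrightarrow{p}0.
\]
This relation is transitive.
\end{itemize}

\begin{lem}\label{three}
Let $H$ be a solution of depth $n$, and let $K=L_n(\cdot,y_0)$. Define $H^{\leq}$ and $H^{\geq}$ by restricting the formula for $H$ to $y\leq y_0$ and to $y\geq y_0$. On the interval where $K$ is finite, $H^{\leq}-K$ is nonincreasing, $H^{\geq}-K$ is nondecreasing, and $R=e^{H-K}$ satisfies
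\begin{equation}\label{3pt}
R(z_2)\leq R(z_1)+R(z_3)\qquad(z_1\leq z_2\leq z_3).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{quad}, $L_n(\cdot,y)-K$ is nonincreasing for $y\leq y_0$ and nondecreasing for $y\geq y_0$. The operation $\bigoplus$ preserves these properties. Inequality \eqref{3pt} then follows from
\begin{equation}\label{split}
e^{H^{\leq}}\vee e^{H^{\geq}}\leq e^H\leq e^{H^{\leq}}+e^{H^{\geq}}.\qedhere
\end{equation}
\end{proof}

\begin{lem}\label{slopes}
Let $T=n\tau\to\infty$ and $p\in\Pi$.

\noindent{\normalfont(a)} Let $K=L_n(\cdot,y_0)$ with $y_0/T\to\Lambda'(p)$, and let $q\in\Pi$ with $q>p$. There is $\kappa>0$ such that $K$ is eventually finite on $[-\kappa T,\kappa T]$ and, for nonrandom sites $a\leq b$ in this interval,
\[
K(b)-K(a)\leq q(b-a)+o_P(T).
\]
For $q<p$ the reverse inequality holds.

\noindent{\normalfont(b)} A function $H$ of the form {\normalfont(ii)} in Theorem \ref{main}, with parameters $n$ and $p$, has slope $p$ at scale $T$.
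\end{lem}

\begin{proof}
(a) Finiteness is clear for small $\kappa$. Take $q'\in(p,q)$ and $\kappa<\Lambda'(q')-\Lambda'(p)$, and apply Lemma \ref{three} to $H=H_n^q$. We have $H^{\leq}(a)\leq H_n^{q'}(a)+(q-q')y_0$. By \eqref{lln} and the convexity of $\Lambda$,
\[
H^{\leq}(a)-H(a)\leq-(q-q')\{\Lambda'(q')-\Lambda'(p)-\kappa\}T+o_P(T).
\]
So $H^{\geq}(a)=H(a)-o_P(1)$ by \eqref{split}. Therefore
\[
K(b)-K(a)\leq H^{\geq}(b)-H^{\geq}(a)\leq H(b)-H(a)+o_P(1)=q(b-a)+o_P(T).
\]
For $q<p$, take $q'\in(q,p)$. The same computation shows that $H^{\leq}(b)=H(b)-o_P(1)$, and we use the monotonicity of $H^{\leq}-K$.

(b) Let $x/T\to u$ and fix a small $\eta>0$. With probability tending to one, the supremum in \eqref{data} is at most $\eta$. On this event
\[
H\leq\eta T+\log2+H_n^{p+\eta}\vee H_n^{p-\eta},
\]
and in particular $H$ is finite. Next let $C=|u|+|\Lambda'(p)|+1$. By \eqref{endpoint} and shift invariance, restricting the formula for $H_n^p(x)$ to $|y|\leq CT$ changes it by $o_P(1)$. Hence $H(x)\geq H_n^p(x)-o_P(T)$. Since $\eta$ is arbitrary, \eqref{lln} gives $H(x)=px+T\Lambda(p)+o_P(T)$.
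\end{proof}

\begin{lem}\label{compare}
Let $T=n\tau\to\infty$ and $K=L_n(\cdot,y_0)$ with $y_0/T\to\Lambda'(p)$. Let $H$ be a solution of depth $n$ with slope $q\in\Pi$ at scale $T$. Then $K\preceq H$ if $q>p$, and $H\preceq K$ if $q<p$.
\end{lem}

\begin{proof}
Suppose $q>p$. Take $q'\in(p,q)$, and let $\kappa$ be given by Lemma \ref{slopes}(a) for $q'$. Let $z_1,z_2$ be the sites in the definition of slope with $z_1/T\to-\kappa/2$ and $z_2/T\to-\kappa/4$. Then $R=e^{H-K}$ satisfies
\[
\log R(z_2)-\log R(z_1)\geq(q-q')(z_2-z_1)+o_P(T),
\]
so $\rho=R(z_1)/R(z_2)\xrightarrow{p}0$. For $z_2\leq a\leq b\leq\kappa T$, two applications of \eqref{3pt} give $R(a)\geq(1-\rho)R(z_2)$ and $R(b)\geq R(a)-R(z_1)$. Thus, when $\rho<1$,
\[
\frac{R(b)}{R(a)}\geq1-\frac{\rho}{1-\rho}
\]
for all such $a$ and $b$ at once. This proves $K\preceq H$. For $q<p$, argue in the same way with two sites to the right of the origin.
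\end{proof}

We now construct a solution of arbitrarily large depth that has the correct slope already at scales which diverge arbitrarily slowly. This is the central step.

\begin{prop}\label{energy}
Let $p\in\Pi$, $t\to\infty$ and $n\tau\geq t$. There is a nonrandom $n'\geq n$ such that $H_{n'}^p$ has slope $p$ at every scale $T\geq t$.
\end{prop}

\begin{proof}
Write $a_j(q)=EH_j^q(0)$, a convex function of $q$. Put $k=\lfloor t^{1/4}/\tau\rfloor$, $s=k\tau$ and $N=\lceil n/k\rceil$. Since $n\tau\leq Ns$, Proposition \ref{free} gives
\[
a_{n+Nk}(p)-a_n(p)=Ns\Lambda(p)+o(Ns),\qquad a_k(p)=s\Lambda(p)+o(s).
\]
The first difference is a sum of $N$ increments of length $k$. So some $n'\in\{n,n+k,\dots,n+(N-1)k\}$ satisfies
\begin{equation}\label{pigeon}
a_{n'+k}(p)\leq a_{n'}(p)+a_k(p)+o(s).
\end{equation}

Define $g(y)=\bigoplus_z\{L_{k,k+n'}(y,z)+pz\}-py$ for $y\in\X_k$. This process is stationary, has mean $a_{n'}(p)$, and is independent of $L_k$. For $r\in\delta\Z$ put
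\[
\varrho(r)=E|g(y+r)-g(y)|=E|\bar H_{n'}^p(r)-pr|.
\]
By \eqref{comp}, $H_{n'+k}^p(0)=\bigoplus_y\{L_k(0,y)+py+g(y)\}$.

Fix $\eta>0$ with $p\pm\eta\in\Pi$. Let $Y_\pm=Y_k^{p\pm\eta}$, sampled conditionally independently given $\omega$, so that $(L_k,Y_+,Y_-)$ is independent of $g$. Set
\[
A_\pm=H_k^{p\pm\eta}(0)\mp\eta Y_\pm+g(Y_\pm).
\]
In (P) we have $E[e^{A_\pm}\mid\omega]=\exp H_{n'+k}^p(0)$, and in (L) we have $A_\pm\leq H_{n'+k}^p(0)$. In either case, Jensen's inequality yields
\begin{equation}\label{e1}
\tfrac12E[A_++A_-]+\tfrac12E|A_+-A_-|=E[A_+\vee A_-]\leq a_{n'+k}(p)+\log2.
\end{equation}
By independence and the convexity of $a_k$,
\begin{equation}\label{e2}
\tfrac12E[A_++A_-]\geq a_k(p)+a_{n'}(p)-\tfrac\eta2E[Y_+-Y_-].
\end{equation}
Given $(L_k,Y_+,Y_-)$, the difference $A_+-A_-$ is a constant plus the centered variable $g(Y_+)-g(Y_-)$. Any centered $U$ satisfies $E|U|\leq E|U+c|+|c|\leq2E|U+c|$ for all $c\in\R$. Hence
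\begin{equation}\label{e3}
E|A_+-A_-|\geq\tfrac12E\varrho(Y_+-Y_-).
\end{equation}
Let $c_\eta=\Lambda'(p+\eta)-\Lambda'(p-\eta)>0$. Combining \eqref{pigeon}--\eqref{e3} with \eqref{endpoint}, we get
\[
E\varrho(Y_+-Y_-)\leq2\eta c_\eta s+o(s).
\]
By \eqref{endpoint} again, $Y_+-Y_-\in[c_\eta s/2,2c_\eta s]$ with probability tending to one. So some nonrandom $r\in\delta\Z$ in this interval satisfies $\varrho(r)\leq(4\eta+o(1))r$.

Let $r_*$ minimize $\varrho(r)/r$ over $\delta\Z\cap(0,s^2]$. The choice of $n'$ did not involve $\eta$, so $\varrho(r_*)/r_*\to0$. Stationarity gives $\varrho(jr_*)\leq|j|\varrho(r_*)$ for $j\in\Z$. Finally $r_*\leq t^{1/2}=o(T)$, so a multiple of $r_*$ nearest to $uT$ can serve as $z$ in the definition of slope.
\end{proof}

\begin{proof}[\textbf{\upshape Proof of Theorem \ref{main}}]
Let $Q$ be a countable dense subset of $\Pi$ containing $p_1,\dots,p_d$. Given $m$, put $t=m\tau$ and $K^q=L_m(\cdot,y^q)$, where $y^q\in\X_m$ is a site nearest to $\Lambda'(q)t$. By (F1), (F2) and a diagonal argument, we can choose $m\leq\min_in_i$ with $t\to\infty$ so slowly that
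\begin{equation}\label{slow}
(\bar K^q)_{q\in Q}\xrightarrow{d}(\cB^q)_{q\in Q}\qquad\text{in }C(\R)^Q.
\end{equation}
Fix $i$ and $q_-<p_i<q_+$ in $Q$. We claim that
\begin{equation}\label{sandwich}
K^{q_-}\preceq H_i\preceq K^{q_+}.
\end{equation}

Suppose first that $H_i$ has the form (i), and take $p\in(p_i,q_+)$. Proposition \ref{energy} provides $n'\geq n_i$ such that $H_{n'}^p$ has slope $p$ at both scales $T_i$ and $t$. It is a solution of depth $n_i$ and also of depth $m$. Applying Lemma \ref{compare} at these two depths gives
\[
H_i\preceq H_{n'}^p\preceq K^{q_+}.
\]
The lower bound follows in the same way with $p\in(q_-,p_i)$.

Suppose next that $H_i$ has the form (ii). By Lemmas \ref{slopes}(b) and \ref{compare}, it lies between two functions of the form (i) whose parameters belong to $(q_-,p_i)$ and $(p_i,q_+)$. So \eqref{sandwich} follows from the first case.

By \eqref{quad}, the function $D=\bar K^{q_+}-\bar K^{q_-}$ is nondecreasing on any given bounded interval for small $\ve$, and $K^{p_i}$ also satisfies \eqref{sandwich}. Hence, for every $M$,
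\[
\sup_{|x|\leq M}|\bar H_i(x)-\bar K^{p_i}(x)|\leq D(M)-D(-M)+o_P(1).
\]
By \eqref{slow}, $D(M)-D(-M)$ converges in law to a nonnegative variable with mean $2M(q_+-q_-)$. Since $q_+-q_-$ can be taken arbitrarily small, the left side tends to $0$ in probability. Together with \eqref{slow}, this proves the theorem.
\end{proof}

\begin{rmk}
The argument uses only independence, shift invariance, \eqref{comp}--\eqref{quad}, (F1)--(F2) and Proposition \ref{free}. It needs no rate of convergence in any of them. Strict convexity and differentiability are required of the continuum function $\Lambda$, but not of its lattice counterpart.
\end{rmk}

\begin{rmk}
Theorem \ref{main} concerns finitely many directions at a time. We do not prove tightness in a Skorokhod space of functions of the direction. Nor do we address the form of Busani's conjecture in which the weights and a direction are fixed and the KPZ scaling is applied around that direction.
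\end{rmk}

\section{Heavy-traffic limit for queues in series}\label{sec:queue}

Consider first-come-first-served single-server queues with i.i.d.\ service times $s_i\geq0$ of mean $\mu$ and variance $\sigma^2>0$. Assume that $\int_0^\infty P(s_0>u)^{1/2}\,du<\infty$. Let the arrival times $a(i)$, $i\in\Z$, be independent of the services, with $a(0)=0$ and stationary ergodic increments of mean $\alpha>\mu$. The departure times from one queue are
\[
d(i)=\max_{j\leq i}\{a(j)+s_j+\dots+s_i\}.
\]
The arrival process is a \emph{fixed point} if the increment sequences of $d$ and $a$ have the same law. For exponential services the Poisson process is a fixed point, by Burke's theorem. Under the above integrability condition, Mairesse and Prabhakar \cite{MP} proved that ergodic fixed points exist for a set of means $\alpha$, and Prabhakar \cite{Pra} proved that they are attractive. These results do not describe the law of a fixed point. The next theorem does so in heavy traffic.

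\begin{theorem}
Let $\alpha\downarrow\mu$ along a sequence, and put $\ve=(\alpha-\mu)/\sigma$. Let $d$ be one of the following.
\begin{itemize}
\item[(a)] An ergodic fixed point with mean $\alpha$.
\item[(b)] The departure process from $n$ independent queues in series, where $n\to\infty$ at any speed, and the interarrival times at the first queue are i.i.d.\ with mean $\alpha$ and uniformly bounded variance.
\end{itemize}
Then
\[
x\mapsto\frac\ve\sigma\big\{d(x/\ve^2)-d(0)-\alpha x/\ve^2\big\}
\]
converges in law in $C(\R)$ to a standard two-sided Brownian motion.
\end{theorem}

\begin{proof}
Pass an arrival process $a$ through $n$ queues, labelled $n,n-1,\dots,1$ in the order of visit, and let $d_n$ be the output. Let $s_{k,i}$ be the service time of customer $i$ at queue $k$. Consider model (L) with $\omega_{k,x}=(s_{k,-x/\delta}-\mu)/\sigma$, and set
\[
f(y)=\frac\ve\sigma\{a(-y/\delta)+\mu y/\delta\},\qquad H(x)=\frac\ve\sigma\{d_n(-x/\delta)+\mu x/\delta-n\mu\}.
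\]
A path from $x$ to $y$ across $n$ rows contains $n+(y-x)/\delta$ sites. Iterating the formula for departures therefore gives $H(x)=\max_y\{L_n(x,y)+f(y)\}$. We verify \eqref{data} with $p=-1$ and $T=n$.

In case (a), take $a$ to be the fixed point. Then $d_n$ has the same increment law as $a$ for every $n$, so we are free to choose $n$. For fixed $\ve$, the ergodic theorem gives $f(y)/y\to-1$ almost surely as $|y|\to\infty$. Hence \eqref{data} holds if $n$ grows fast enough.

In case (b), $f(y)+y$ is a centered random walk with variance at most $C|y|$. Doob's inequality on the intervals $|y|\leq2^jn$, $j\geq0$, shows that the supremum in \eqref{data} has expectation $O(n^{-1/2})$.

Theorem \ref{main} now gives $\bar H\xrightarrow{d}\cB^{-1}$. The process in the statement has the law of $x\mapsto\bar H(-x)-x$, and the result follows.
\end{proof}

\section{Appendix: Proof of Proposition \ref{free}}\label{sec:app}

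Since $E|X|=EX+2EX^-$, it suffices to prove integrability and the two bounds
\begin{equation}\label{two}
\limsup EH_n^p(0)/T\leq\Lambda(p),\qquad E\big(H_n^p(0)/T-\Lambda(p)\big)^-\to0.
\end{equation}

\subsection{Last-passage percolation}

The law of $G(j,k)=\ve^{-1}L_k(0,\delta j)$ does not depend on $\ve$. Martin \cite[Theorems 2.3 and 2.4]{Mar} proved, under our moment assumption, that the almost sure limit $\gamma(u)=\lim_kG(\lfloor ku\rfloor,k)/k$ is finite and continuous on $[0,\infty)$, and that $\gamma(u)\sim2\sqrt u$ as $u\to\infty$. So for each $\kappa>0$ we have $\gamma(u)\leq(2+\kappa)\sqrt u+C_\kappa$. Consequently
\[
\Lambda_\ve:=\sup_{u>0}\{\ve\gamma(u)+p\delta u\}\leq\Lambda(p)+o(1).
\]

\emph{Upper bound.} We show that $EH_n^p(0)\leq n\Lambda_\ve$ for all $n$ and $\ve$; compare \cite{BBM}. Keep $n$ and $\ve$ fixed and let $M>0$. Put $X=\max_{0\leq y\leq M}\{L_n(0,y)+py\}$, and let $Y$ be the leftmost maximizer. Repeat this maximization in successive groups of $n$ rows, each time starting from the previous endpoint. This produces i.i.d.\ copies $(X_i,Y_i)$ of $(X,Y)$ with
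\[
L_{kn}(0,Y_1+\dots+Y_k)\geq\sum_{i\leq k}(X_i-pY_i).
\]
Let $u>EY/(n\delta)$. With probability tending to one as $k\to\infty$, we can continue the path along row $kn+1$ to the site $\delta\lfloor(kn+1)u\rfloor$. This adds $O(k)$ independent centered weights, whose sum is $o_P(k)$. The law of large numbers gives
\[
EX-pEY\leq n\ve\gamma(u)\leq n\Lambda_\ve-pn\delta u.
\]
Let $u\downarrow EY/(n\delta)$ and then $M\to\infty$. This proves the claim. Since $H_n^p(0)\geq L_n(0,0)$, it also proves integrability.

\emph{Lower bound.} Fix an integer $m\geq1$. Put $v=1/p^2$, $w=\delta\lfloor vm/\delta\rfloor$ and $k=\lfloor n/m\rfloor$. Then
\[
H_n^p(0)\geq\sum_{i=0}^{k-1}\big\{L_{im,(i+1)m}(iw,(i+1)w)+pw\big\}+\ve\sum_{i=km+1}^n\omega_{i,kw}.
\]
The terms of the first sum are i.i.d. By Doob's inequality applied to each row, they are bounded in $L^2$ uniformly in $\ve$. By (F1), they converge in law to $\cL_m(0,vm)+pvm$. So the right side divided by $n$ converges in $L^1$ to
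\[
c_m=E\cL_m(0,vm)/m+pv.
\]
As $m\to\infty$, we have $\cL_m(0,vm)/m\to2\sqrt v$ almost surely \cite{HMO}, and also $\cL_m(0,vm)\geq B_1(vm)$. Fatou's lemma gives $\liminf_mc_m\geq2\sqrt v+pv=\Lambda(p)$. This proves \eqref{two} for model (L).

\subsection{The directed polymer}

Integrability is clear in this model. Let $\mathbf P^p$ be the law of the walk from $0$ whose steps $\pm\sqrt\tau=\pm\delta/2$ have probabilities proportional to $e^{\pm p\sqrt\tau}$. Put
\[
W_n=\mathbf E^p\exp\Big(\sum_{i=1}^n(\ve\omega_{i,S_i}-\lambda(\ve))\Big).
\]
This is a mean-one martingale for the filtration $(\mathcal F_n)$ of the weights, and
\[
H_n^p(0)=\log W_n+n\log\cosh(p\sqrt\tau)=\log W_n+T(p^2/2+o(1)).
\]
So we must prove \eqref{two} with $\log W_n$ and $-1/24$ in place of $H_n^p(0)$ and $\Lambda(p)$. We will repeatedly use the decomposition
\begin{equation}\label{markov}
W_{k+j}/W_k=\sum_x\pi_k(x)W_j^{k,x}.
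\end{equation}
Here $\pi_k$ is the $\mathcal F_k$-measurable endpoint distribution of the polymer, and each $W_j^{k,x}$ is a copy of $W_j$ independent of $\mathcal F_k$.

Let $\varphi_t$ be the centered Gaussian density with variance $t$, and let $\widehat\cZ_t(x,y)=\cZ(0,x;t,y)/\varphi_t(y-x)$. We use the following known facts.

\medskip\noindent
(Z1) The field $\cZ$ is continuous and positive, satisfies the Chapman--Kolmogorov equation, is shift invariant in law, and is independent over disjoint time intervals. The field $\widehat\cZ_t$ has mean one, its law is invariant under all translations of $\R^2$, and $M_t=\sup_{[0,1]^2}\widehat\cZ_t$ is square integrable \cite{AJRS}.

\medskip\noindent
(Z2) $t^{-1}E\log\cZ(0,0;t,0)\to-1/24$ as $t\to\infty$. This follows from \cite{ACQ} and the tail bounds of \cite{CG}.

\medskip\noindent
(Z3) $t^{-1}\log E[\cZ(0,0;t,0)^\theta]\to(\theta^3-\theta)/24$ as $t\to\infty$, for every $\theta>0$ \cite{DT}.

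\begin{lem}\label{logmom}
For every $t>0$ there is $C_t$ such that $E(\log W_n)^2\leq C_t$ for all small $\ve$ and all $n\leq t/\tau$.
\end{lem}

\begin{proof}
For small $\ve$ we have $\chi:=e^{\lambda(2\ve)-2\lambda(\ve)}-1\leq\sqrt\tau$. Two independent walks with law $\mathbf P^p$ coincide at time $k$ with probability $u_k\leq Ck^{-1/2}$. With $k_0=0$ and $\kappa$ a large constant,
\[
EW_n^2=\sum_{r\geq0}\chi^r\sum_{0<k_1<\dots<k_r\leq n}\prod_{i=1}^ru_{k_i-k_{i-1}}
\leq e^{\kappa t}\sum_{r\geq0}\Big(C\sqrt\tau\sum_{k\geq1}\frac{e^{-\kappa\tau k}}{\sqrt k}\Big)^r\leq2e^{\kappa t}=:A.
\]
This controls $\log^+W_n$. By \eqref{markov}, it also gives $E[(W_n/W_\zeta)^2\mid\mathcal F_\zeta]\leq A$ for all stopping times $\zeta\leq n$.

We turn this reverse H\"older inequality into a lower tail bound by a classical stopping argument; compare \cite{Kaz}. Let $\zeta_0=0$, and let $\zeta_{i+1}$ be the first $k>\zeta_i$ with $W_k\leq W_{\zeta_i}/2$. On $\{\zeta_i\leq n\}$, optional stopping and the Cauchy--Schwarz inequality give
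\[
1=E[W_{n\wedge\zeta_{i+1}}/W_{\zeta_i}\mid\mathcal F_{\zeta_i}]\leq\tfrac12+\{A\,P(\zeta_{i+1}>n\mid\mathcal F_{\zeta_i})\}^{1/2}.
\]
Hence $J=\max\{i:\zeta_i\leq n\}$ satisfies $P(J\geq i)\leq(1-1/(4A))^i$.

Let $\omega^*$ be the maximum of $|\omega_{k,x}|$ over the at most $(n+1)^2$ sites that the walk can reach by time $n$. In one step, $\log W$ decreases by at most $\lambda(\ve)+\ve\omega^*$. Therefore
\[
\log^-W_n\leq(J+1)(\log2+\lambda(\ve)+\ve\omega^*).
\]
Since $\|\omega^*\|_{L^4}\leq C\log(n+2)$ and $n\leq t/(4\ve^4)$, the right side is bounded in $L^2$.
\end{proof}

From now on, fix $t\geq3$, and put $m=2\lfloor t/(2\tau)\rfloor$ and $k=\lfloor n/m\rfloor$. Then $k/T\to1/t$ and $\X_m=\delta\Z$.

\emph{Lower bound.} By \eqref{markov} and Jensen's inequality,
\[
\log(W_{(i+1)m}/W_{im})\geq\sum_x\pi_{im}(x)\log W_m^{im,x}.
\]
Given $\mathcal F_{im}$, the right side has mean $E\log W_m$ and, by Lemma \ref{logmom}, second moment at most $C_t$. The last, incomplete block is bounded below in the same way. By orthogonality of martingale differences,
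\begin{equation}\label{low}
E(\log W_n-kE\log W_m)^-\leq\sqrt{C_t}\,(\sqrt k+1)=o(T).
\end{equation}
The contribution to $W_m$ of endpoints outside $[-a,a]$ has mean $\mathbf P^p(|S_m|>a)$, which is uniformly small for large $a$. So (F1) implies
\[
W_m\xrightarrow{d}\mathcal W=\int\varphi_t(y-pt)\widehat\cZ_t(0,y)\,dy.
\]
Lemma \ref{logmom}, Jensen's inequality and (Z1) now give
\[
E\log W_m\to E\log\mathcal W\geq E\log\widehat\cZ_t(0,0).
\]
By (Z2), the last quantity is $-t/24+o(t)$ as $t\to\infty$. Since $t$ is arbitrary, \eqref{low} proves the second bound in \eqref{two}.

\emph{Upper bound.} We use the fractional moment coarse graining of \cite{CV}, as in \cite{Nak}. Fix $\theta\in(0,1)$. Let $b=\delta\lfloor1/\delta\rfloor$ and $I_j=\delta\Z\cap[jb,(j+1)b)$. For a probability measure $\nu$ on $I_0$, let $W(\nu,j)$ be defined like $W_m$, but with initial distribution $\nu$ and restricted to $S_m\in I_j$. Put
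\[
\Xi=\sum_{j\in\Z}\sup_\nu E[W(\nu,j)^\theta].
\]
Decompose $W_{km}$ according to the intervals containing $S_m,\dots,S_{km}$. Using $(\sum w_i)^\theta\leq\sum w_i^\theta$ and conditioning block by block, we get $EW_{km}^\theta\leq\Xi^k$. Hence
\begin{equation}\label{up}
E\log W_n\leq E\log W_{km}\leq\frac k\theta\log\Xi.
\end{equation}

To pass to the limit in $\Xi$, note that $EW(\nu,j)\leq1$ and
\[
W(\nu,j)\leq U_j:=\max_{x\in I_0,\,y\in I_j}\frac{e^{L_m(x,y)+p(y-x)}}{\delta\cosh^m(p\sqrt\tau)}.
\]
So $E[W(\nu,j)^\theta]\leq E[(U_j\wedge a)^\theta]+a^{\theta-1}$ for every $a>0$. By (F1), $U_j$ converges in law to the supremum of $\varphi_t(y-x-pt)\widehat\cZ_t(x,y)$ over $[0,1]\times[j,j+1]$. Moreover, Jensen's inequality and a Chernoff bound for $S_m$ give $E[W(\nu,j)^\theta]\leq C_t'e^{-\theta|j|/2}$, uniformly in $\ve$ and $\nu$. Using the translation invariance in (Z1), we conclude that
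\begin{equation}\label{Xi}
\limsup\Xi\leq E[M_t^\theta]\sum_j\sup_{|z-j|\leq1}\varphi_t(z-pt)^\theta\leq C\sqrt t\,E[M_t^\theta].
\end{equation}
Here and below, $C$ and $c$ are positive constants that do not depend on $t$.

It remains to bound $E[M_t^\theta]$. Let $\mathcal G$ be generated by the noise on the time interval $[1,t-1]$, and put
\[
X=\iint\varphi_2(u)\,\cZ(1,u;t-1,w)\,\varphi_2(w)\,du\,dw.
\]
By (Z1), we have
\[
E\sup_{x\in[0,1]}\cZ(0,x;1,u)\leq C\varphi_2(u),\qquad E\sup_{y\in[0,1]}\cZ(t-1,w;t,y)\leq C\varphi_2(w).
\]
The Chapman--Kolmogorov equation then gives $E[M_t\mid\mathcal G]\leq C\sqrt t\,X$, so $E[M_t^\theta]\leq Ct^{\theta/2}E[X^\theta]$.

The variable $V=\cZ(-1,0;t+1,0)$ satisfies $E[V\mid\mathcal G]=X$. By (Z1) and Minkowski's inequality, it also satisfies $E[V^2\mid\mathcal G]\leq CX^2$. H\"older's inequality in the form
\[
E[V\mid\mathcal G]^{2-\theta}\leq E[V^\theta\mid\mathcal G]\,E[V^2\mid\mathcal G]^{1-\theta}
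\]
gives $E[V^\theta\mid\mathcal G]\geq cX^\theta$. Thus $E[M_t^\theta]\leq Ct^{\theta/2}E[\cZ(0,0;t+2,0)^\theta]$. Inserting this in \eqref{up} and \eqref{Xi}, we obtain
\[
\limsup\frac{E\log W_n}{T}\leq\frac1{\theta t}\log\big(Ct\,E[\cZ(0,0;t+2,0)^\theta]\big).
\]
By (Z3), the right side tends to $(\theta^2-1)/24$ as $t\to\infty$. Letting $\theta\to0$ proves the first bound in \eqref{two}, and completes the proof of Proposition \ref{free}.\qed

\end{document}
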